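\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\begin{document}
\title{Isotrivial pencils and K3 surfaces of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct K3 surfaces of geometric Picard number one that are dominated by a product of two curves, admit a rational self-map of degree greater than one, and have Zariski dense rational points over a global field. They belong to explicit nine-dimensional families in characteristics three and five whose monodromy group contains $\operatorname{SO}(21)$. A thirteen-dimensional family of Jacobian elliptic K3 surfaces is treated by the same method.
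\end{abstract}
\maketitle

\section{Introduction}
Let $\X$ be a projective K3 surface over a field. When its Picard number is large, $\X$ often shares some of the good properties of an abelian surface. It may be \emph{dominated by a product of curves}, as are Kummer surfaces and double planes branched along six lines \cite{Pa}. It may carry a dominant \emph{rational self-map} of degree greater than one, such as fiberwise multiplication in an elliptic fibration. And its rational points may be \emph{potentially dense}, that is, Zariski dense over a finite extension of the ground field, as happens for elliptic K3 surfaces over number fields \cite{BT}.

The work of Clingher and Malmendier on Nikulin involutions \cite{CM} shows how such structures are usually found. One begins with a curve of genus one over a function field, writes down its isogenies and twisted forms, and spreads them out over $\PP^1$. The results are rational maps between K3 surfaces and, in Picard rank $17$ and $18$, explicit relations with abelian surfaces. An elliptic fibration is indispensable here, so the method gives nothing in Picard number one.

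In Picard number one, each of the three properties is the subject of a well-known problem. A very general complex K3 surface is not expected to be dominated by a product of curves; see Schoen \cite{Sc} for the general question, and Chen and Gounelas \cite{CG} for surfaces of Picard number one whose transcendental cohomology has only scalar endomorphisms. Nor is it expected to have a self-map of degree greater than one \cite{Ded}. A proof of this appears in the preprint \cite{Ch}, and the question is posed again in \cite[Problem~8]{JS}. Potential density is expected to hold. Hassett and Tschinkel gave examples over complex function fields \cite{HT}, and van Luijk gave examples over $\mathbb{Q}$ with infinitely many rational points \cite{vL}, but density remains open over number fields.

We show that in positive characteristic a single K3 surface of geometric Picard number one can have all three properties. The surfaces are
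\begin{equation}\label{intro}
\begin{array}{ll}
 y^2=x^6+a\,x+b & \text{in characteristic } 5,\\[0.3em]
 x_1^4+x_2^4+a_1x_1+a_2x_2+b=0 \quad & \text{in characteristic } 3,
\end{array}
\end{equation}
where, in characteristic $p$, the coefficients $a,a_1,a_2$ are binary forms of degree $p$ and $b$ is a binary form of degree $p+1$. The elliptic fibration is replaced by a pencil of curves of genus two or three, all of whose smooth members are twists of one curve over $\F_p$. The fiberwise isogeny is replaced by the twisted Frobenius map. Because the pencil has base points, it does not force a second divisor class.

Every smooth surface (\ref{intro}) is birational to a quotient of a product of curves and has a self-map of degree $p^2$ (Proposition~\ref{prop_K3}). Its rational points are potentially dense unless the ground field is algebraic over $\F_p$ (Theorem~\ref{thm_potential}). The main point is that these properties leave no trace in the monodromy group: it contains $\operatorname{SO}(21)$, just as for the complete family of polarized K3 surfaces (Theorem~\ref{thm_monodromy}). In particular, we obtain K3 surfaces over $\F_5(u)$ of geometric Picard number one whose $\F_5(u)$-points are Zariski dense (Corollary~\ref{cor_main}).

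We do not settle any of the three problems in characteristic zero. The self-maps are inseparable, and Remark~\ref{rem_zero} shows that our families have no complex analogue. The tools are not new. The constancy of moduli for forms of degree $p+1$ goes back to Lang's theorem and is studied by Beauville \cite{Be}, and the Frobenius endomorphism attached to such a form is discussed by Cheng \cite{Cheng}. That isotrivial curves can have infinitely many points is the classical exception to the Mordell conjecture over function fields \cite{Sa}. The use of a multisection to obtain density follows \cite{BT}, and the computation of monodromy by fourth moments is the method of Larsen and Katz \cite{Ka}.

Section~2 describes the curves over a field, and Section~3 spreads them out to K3 surfaces. Section~4 determines the monodromy groups and Picard numbers, also for a related elliptic family. Rational points are the subject of Section~5.

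\section{Frobenius maps and torsors}\label{setup}
Throughout, either $p=3$ and $n=2$, or $p=5$ and $n=1$. For a matrix $T$, we write $T^{(q)}$ for the matrix of $q$-th powers of its entries and $T^{\mathsf t}$ for its transpose. Let $k$ be a field of characteristic $p$. Given $A=(A_1,\dots,A_n)\in k^n$ and $B\in k$, define a form in $v=(x_1,\dots,x_n,z)^{\mathsf t}$ by
\begin{equation}\label{form}
 h(v)=\sum_{i=1}^n x_i^{p+1}+z^p\Big(\sum_{i=1}^nA_ix_i+Bz\Big)=v^{(p)\mathsf t}Mv,
 \qquad M=\begin{pmatrix}1_n&0\\A&B\end{pmatrix}.
\end{equation}
Let $\C_{A,B}$ be the plane quartic $h=0$ if $p=3$, and the curve $y^2=h$ in $\PP(1,1,3)$ if $p=5$. Linear substitutions in $v$ are understood to fix $y$. The curve $\C=\C_{0,1}$ is defined over $\F_p$ and is smooth of genus three or two, respectively. It carries an action of the finite unitary group
\[
 \Gamma=\{\gamma\in\operatorname{GL}_{n+1}(\F_{p^2}) : \gamma^{(p)\mathsf t}\gamma=1\}.
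\]
All curves with $B\neq0$ are twists of $\C$:

\begin{lemma}\label{lem_torsor}
Let $A_1,\dots,A_n,B$ be functions on a scheme $S$ over $\F_{p^2}$, with $B$ invertible. The scheme $I$ of matrices $T$ with $T^{(p)\mathsf t}MT=1$ is an \'etale $\Gamma$-torsor over $S$. The substitution $v=Tw$ induces an isomorphism $(\C\times I)/\Gamma\cong\C_{A,B}$ over $S$.
\end{lemma}
\begin{proof}
The endomorphism $\sigma(T)=(T^{(p)\mathsf t})^{-1}$ of $\operatorname{GL}_{n+1}$ has zero differential and fixed group $\Gamma$. By the Lang--Steinberg theorem \cite[Thm.~10.1]{St}, the map $T\mapsto\sigma(T)T^{-1}$ is surjective. It is \'etale and its fibers are the cosets $T\Gamma$, so it is a $\Gamma$-torsor. Its pullback along $M\colon S\to\operatorname{GL}_{n+1}$ is $I$. Since $h(Tw)=\sum w_i^{p+1}$, we have $\C\times I\cong\C_{A,B}\times_SI$, and it remains to divide by $\Gamma$.
\end{proof}

The $p^2$-power Frobenius of $\C$ commutes with $\Gamma$ and therefore descends to every twist. On the chart $z=1$, put $r_i=(x_i^p+A_i)^p$ and $\delta=B^p-\sum A_ir_i$, and define
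\begin{equation}\label{selfmap}
 \varphi\colon\quad x_i\mapsto \frac{B\,r_i}{\delta},\qquad y\mapsto\frac{B^3y^{25}}{\delta^3},
\end{equation}
where the second formula applies only if $p=5$.

\begin{lemma}\label{lem_frobenius}
For $B\ne0$, Equation~(\ref{selfmap}) defines a $k$-morphism $\varphi\colon\C_{A,B}\to\C_{A,B}$ of degree $p^2$. Over $\bar k$, the substitution $v=Tw$ identifies it with the $p^2$-power Frobenius of $\C$.
\end{lemma}
\begin{proof}
From $M=(T^{(p)\mathsf t})^{-1}T^{-1}$ we get $M^{(p)\mathsf t}=(T^{(p)\mathsf t})^{-1}(T^{(p^2)})^{-1}$. Hence the Frobenius map sends $y$ to $y^{p^2}$ and $v$ to
\begin{equation}\label{vprime}
 v'=Tw^{(p^2)}=M^{-1}M^{(p)\mathsf t}v^{(p^2)}=(r_1,\dots,r_n,\delta/B)^{\mathsf t}.
\end{equation}
Normalizing the last coordinate gives (\ref{selfmap}). A rational map between smooth projective curves is a morphism.
\end{proof}

\begin{proposition}\label{prop_points}
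Let $B\neq0$ and $P\in\C_{A,B}(k)$, and let $w\in\C(\bar k)$ correspond to $P$. If $w\notin\C(\bar\F_p)$, then $\C_{A,B}(k)$ is infinite. This applies when $p=5$, the point $P$ has $x_1=0$, and $A^6/B^5\notin\bar\F_5$.
\end{proposition}
\begin{proof}
The points $\varphi^m(P)$ are $k$-rational and correspond to $w^{(p^{2m})}$. They are pairwise distinct unless $w$ is defined over a finite field.

For the last claim, consider the rational function $J=\sum w_i^{126}/(\sum w_i^6)^{21}$ on $\C$, which is defined over $\F_5$. Its numerator equals $v'^{(5)\mathsf t}Mv$ and its denominator equals $h(v)^{21}$. At $v=(0,1)^{\mathsf t}$ we have $Mv=(0,B)^{\mathsf t}$, $h(v)=B$, and $\delta=B^5-A^6$. By (\ref{vprime}),
\[
 J(w)=\frac{(\delta/B)^5B}{B^{21}}=\Big(1-\frac{A^6}{B^5}\Big)^5\notin\bar\F_5. \qedhere
\]
\end{proof}

\section{Application to pencils on K3 surfaces}\label{construction}
Let $K$ be a field of characteristic $p$. Take forms $a_1,\dots,a_n$ of degree $p$ and a form $b\ne0$ of degree $p+1$ in $K[t_0,t_1]$, and set
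\[
 F=\sum_{i=1}^n\big(x_i^{p+1}+a_ix_i\big)+b.
\]
The surfaces of Equation~(\ref{intro}) are
\begin{equation}\label{Xsurface}
 \X=\{F=0\}\subset\PP^3\quad(p=3),\qquad \X=\{y^2=F\}\subset\PP(1,1,1,3)\quad(p=5).
\end{equation}
If $p=5$ we write $x,a$ for $x_1,a_1$. Each family has thirteen coefficients and contains a smooth member, given by $a_i=0$ and $b=t_0^{p+1}+t_1^{p+1}$. Smooth members are K3 surfaces of degree four or two. On the chart $t_1=1$ we put $t=t_0$. The member of the pencil $[t_0:t_1]$ over $t$ is the curve $\C_{A,B}$ with $A_i=a_i(t)$ and $B=b(t)$.

\begin{proposition}\label{prop_K3}
The smooth surfaces in Equation~(\ref{Xsurface}) have these properties:
\begin{enumerate}
\item Over $\bar K$, the surface $\X$ is birational to $(\C\times\D)/G$, for a smooth projective curve $\D$ and a subgroup $G\subset\Gamma$ acting diagonally.
\item $\X$ has a dominant rational self-map of degree $p^2$ defined over $K$.
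\item Each of the two families has nine moduli.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Apply Lemma~\ref{lem_torsor} over $S=\{b(t)\neq0\}\subset\mathbb{A}^1_{\bar K}$. Let $\D$ be the smooth completion of a connected component of $I$, and let $G$ be the stabilizer of that component.

(2) Apply Lemma~\ref{lem_frobenius} with $k=K(t)$.

(3) For a vector $(\xi,\tau)$ with $x$-part $\xi$ and $t$-part $\tau$, the coefficient of $\epsilon^2$ in $F(x+\epsilon\xi,t+\epsilon\tau)$ is
\[
 \sum_i\Big(\tfrac12x_i\,\partial_\tau^2a_i+\xi_i\,\partial_\tau a_i\Big)+\tfrac12\partial_\tau^2b .
\]
It vanishes identically if $\tau=0$. Conversely, its vanishing implies $\partial_\tau^2a_i=0$ for all $i$. For general $a_i$ this forces $\tau=0$, as one sees from $a=t_0^3t_1^2$ and from $(a_1,a_2)=(t_0^2t_1,t_0t_1^2)$.

Thus a linear substitution carrying one general form $F$ to another preserves the subspace $t_0=t_1=0$. It acts on $(t_0,t_1)$ by an element of $\operatorname{GL}_2$, and by $x\mapsto Qx+L(t_0,t_1)$. Comparing the terms of degree $p+1$ in $x$ shows that $Q$ lies in a finite unitary group. Comparing those of degree $p$ gives $L=0$. So the general fibers of the map to moduli are finite unions of $\operatorname{GL}_2$-orbits. These have dimension four because polarized K3 surfaces have finite automorphism groups, and $13-4=9$.
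\end{proof}

\subsection{Elliptic fibrations}
In characteristic three there is a similar family of Jacobian elliptic surfaces, with Weierstrass model
\begin{equation}\label{Ysurface}
 \mathcal{Y}\colon\quad y^2=x^3+a\,x+b,\qquad \deg a=8,\quad\deg b=12 .
\end{equation}
A singular point can occur only over a common root of $a$ and $(b')^3-(a')^3b$, so the general member is a smooth K3 surface. There are $22$ coefficients. Dividing by $\operatorname{GL}_2$ and by the translations of $x$ by a quartic form leaves thirteen moduli. Let $\E$ be the supersingular elliptic curve $y^2=x^3+x$ over $\F_3$.

\begin{proposition}\label{prop_elliptic}
Over $\bar K$, every smooth surface $\mathcal{Y}$ is dominated by $\E\times\D$ for some curve $\D$. The same is true of every genus-one fibration with Jacobian $\mathcal{Y}$.
\end{proposition}
\begin{proof}
The generic fiber of $\mathcal{Y}$ has $j$-invariant zero. This curve, and any torsor under it, therefore becomes isomorphic to $\E$ over a finite extension $\bar K(\D)$ of $\bar K(t)$.
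\end{proof}

\section{Examples with Picard numbers $1$ and $2$}
We consider three families over $\F_p$, each parametrized by an affine space $\mathbb{A}^m$:
\begin{itemize}
\item[(Q)] the quartics (\ref{Xsurface}) in characteristic three;
\item[(S)] the double sextics (\ref{Xsurface}) in characteristic five, with $a$ variable and
\begin{equation}\label{fixedb}
 b=t_0^2t_1^2\,(t_0^2+t_0t_1+t_1^2);
\end{equation}
\item[(W)] the Weierstrass models (\ref{Ysurface}).
\end{itemize}
In case (S), a singular point can occur only over a root of $b$ at which $(b')^5=(a')^5a$, so the general member is smooth. In each case let $U\subset\mathbb{A}^m$ be the locus of smooth surfaces. Fix a prime $\ell\ne p$. Let $V\subset H^2(\,\cdot\,,\mathbb{Q}_\ell(1))$ be the orthogonal complement of the polarization in cases (Q) and (S), and of the section and the fiber in case (W). This is an orthogonal representation of $\pi_1(U)$, pure of weight zero, of dimension $21$, $21$, and $20$, respectively. Let $\mathbf{G}\subset\operatorname{O}(V)$ be the Zariski closure of the image of $\pi_1(U_{\bar\F_p})$.

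\subsection{The fourth moment}
Let $q$ run through the powers of $p$. We regard $\mathbb{A}^m(\F_q)$ as a probability space with the uniform measure and write $\Ex$ for the mean. On $U(\F_q)$, let $\operatorname{tr}$ be the trace of Frobenius on $V$, which is a rational number. The next statement is a version of Larsen's alternative \cite{Ka}.

\begin{lemma}\label{lem_Larsen}
Suppose there are real random variables $\eta_t$, $t\in\PP^1(\F_q)$, of mean zero and any four of them independent, such that $q\operatorname{tr}=\sum_t\eta_t+O(1)$ uniformly on $U(\F_q)$ and
\begin{equation}\label{moments}
 \sum_t\Ex(\eta_t^2)=q^2+o(q^2),\qquad \sum_t\Ex(\eta_t^4)=o(q^4).
\end{equation}
Then either $\mathbf{G}\supset\operatorname{SO}(V)$, or $\pi_1(U)$ acts on $V$ through a finite group.
\end{lemma}
\begin{proof}
By independence,
\[
 \Ex\Big(\Big(\sum_t\eta_t\Big)^4\Big)=\sum_t\Ex(\eta_t^4)+3\sum_{t\neq t'}\Ex(\eta_t^2)\,\Ex(\eta_{t'}^2)\le3q^4+o(q^4).
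\]
The points outside $U$ contribute non-negatively, so
\[
 \limsup_{q\to\infty}\ q^{-m}\sum_{U(\F_q)}\operatorname{tr}^4\le3 .
\]
By the trace formula and Deligne's bounds \cite[Thm.~3.3.1]{De}, the expression $q^{-m}\sum\operatorname{tr}^4$ differs by $O(q^{-1/2})$ from the trace of the $q$-Frobenius on the $\mathbf{G}$-coinvariants of $V^{\otimes4}$. The eigenvalues of the $p$-Frobenius on this space have absolute value one, and suitable powers of them are simultaneously close to $1$. Hence the space has dimension at most three. The group $\mathbf{G}$ is reductive \cite[Thm.~3.4.1]{De}, so $\dim\operatorname{End}_{\mathbf{G}}(V\otimes V)\le3$.

It follows that the three summands of $V\otimes V=\mathbb{Q}_\ell\oplus\operatorname{Sym}^2_0V\oplus\bigwedge^2V$ are absolutely irreducible. The Lie algebra of $\mathbf{G}$ is a subrepresentation of $\bigwedge^2V=\mathfrak{so}(V)$, so it is either everything or zero. In the second case $\mathbf{G}$ is finite. The same decomposition shows that $\operatorname{End}_{\mathbf{G}}(V)=\mathbb{Q}_\ell$, so the centralizer of $\mathbf{G}$ in $\operatorname{O}(V)$ is $\{\pm1\}$. The normalizer of $\mathbf{G}$ is then finite, and it contains the image of $\pi_1(U)$.
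\end{proof}

\begin{lemma}\label{lem_moments}
The families \textup{(Q)}, \textup{(S)}, and \textup{(W)} satisfy the hypothesis of Lemma~\ref{lem_Larsen}.
\end{lemma}
\begin{proof}
Choose a representative in $\F_q^2$ for each $t\in\PP^1(\F_q)$, and let $A$ and $B$ be the values there of the forms defining the surface. Every variable form has degree at least three. Its values at four distinct points $t$ are therefore independent and uniform.

Let $N_t$ be the number of $\F_q$-points on the affine curve over $t$. The remaining points of the surface are the base points of the pencil in cases (Q) and (S), of which there are at most four, and the $q+1$ points of the section in case (W). A smooth member has $1+q+q^2+q\operatorname{tr}$ points in the first two cases and $1+2q+q^2+q\operatorname{tr}$ points in the third. In all cases,
\[
 q\operatorname{tr}=\sum_t(N_t-q)+O(1).
\]
We always have $N_t=O(q)$, and the Weil bound gives $N_t-q=O(q^{1/2})$ if the curve is geometrically irreducible. Let $\chi$ be the quadratic character of $\F_q$.

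(W) Put $\eta_t=N_t-q=\sum_x\chi(x^3+Ax+B)$. The $q$ summands are pairwise independent, with mean zero and variance $1-1/q$. Thus $\Ex(\eta_t)=0$ and $\Ex(\eta_t^2)=q-1$. All the curves are geometrically irreducible, so $\Ex(\eta_t^4)=O(q^2)$.

(Q) Put $\eta_t=N_t-q$. Each of the $q^2$ points $(x_1,x_2)$ lies on the curve with probability $1/q$, and these events are pairwise independent. Again $\Ex(\eta_t)=0$ and $\Ex(\eta_t^2)=q-1$. The curve is smooth if $B\neq0$. If $B=0$, choose $\beta_i$ with $\beta_i^9=-A_i$ and put $x_i=s_i+\beta_i^3$. The equation becomes
\[
 s_1^4+s_2^4+(\beta_1s_1+\beta_2s_2)^3=0 .
\]
It is irreducible when its two homogeneous parts are coprime, that is, when $A_1^4+A_2^4\neq0$. Reducible curves thus have probability $O(q^{-2})$, and $\Ex(\eta_t^4)=O(q^2)$.

(S) Now $B=b(t)$ is fixed. Put $g(x)=x^5+B/x$ and
\[
 \eta_t=N_t-q-\chi(B)=\sum_{x\ne0}\chi(x)\,\chi\big(A+g(x)\big).
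\]
This has mean zero, and $\sum_t\chi(b(t))=O(1)$ by (\ref{fixedb}). The mean of $\chi(A+c)\chi(A+c')$ is $1-1/q$ if $c=c'$ and $-1/q$ otherwise. Since $\sum_x\chi(x)=0$, we obtain
\[
 \Ex(\eta_t^2)=\sum_{g(x)=g(x')}\chi(xx').
\]
The terms with $x=x'$ contribute $q-1$. If $B=0$ there are no others. If $B\ne0$, the others are indexed by the points of the curve $xx'(x-x')^4=B$, on which $\chi(xx')=\chi(B)$. This curve is geometrically irreducible because the form on its left side is not a proper power. Therefore
\[
 \Ex(\eta_t^2)=q\big(1+\chi(b(t))\big)+O(q^{1/2}),
\]
and the sum over $t$ is $q^2+O(q^{3/2})$. Finally, $\eta_t=O(q^{1/2})$ unless $A=B=0$. That event has probability $1/q$ at each of the at most four roots of $b$, and it does not occur elsewhere. Hence $\sum_t\Ex(\eta_t^4)=O(q^3)$.
\end{proof}

\subsection{Special members}
Call a smooth projective surface over a finite field \emph{supersingular} if the eigenvalues of Frobenius on $H^2(\,\cdot\,,\mathbb{Q}_\ell(1))$ are roots of unity. Blow-ups preserve this property, and pullback by a surjective morphism is injective on cohomology. So a surface dominated by a supersingular surface is supersingular.

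\begin{lemma}\label{lem_special}
Each of the families \textup{(Q)}, \textup{(S)}, and \textup{(W)} has a member over a finite field with at most rational double points whose minimal resolution is not supersingular.
\end{lemma}
\begin{proof}
The cohomology of a resolution of $(C_1\times C_2)/G$ contains $(H^1(C_1)\otimes H^1(C_2))^G$. In each case we find a Frobenius eigenvalue of slope $1/2$ in such a space, whereas a supersingular surface has only slope $1$ in degree two. We enlarge the finite field as needed. In characteristic three, fix a separable binary quartic $c$ such that $\E_c\colon w^2=c(t)$ is ordinary.

(W) The surface $y^2=x^3+c^2x$ has four singular points of type $D_4$. It is birational to $(\E\times\E_c)/\{\pm1\}$, and $\E$ is supersingular.

(Q) The surface $x_1^4+x_2^4=c$ is smooth. By $s=x_1/x_2$ and $w=x_2^2(s^4+1)$ it dominates $w^2=(s^4+1)\,c(t)$. This is a model of the Kummer surface of $\E'\times\E_c$, where $\E'$ has $j$-invariant $1728=0$ and is supersingular.

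(S) Take $a=0$. The surface $y^2=x^6+b$ has two singular points of type $A_5$. Write $\C$ as $Y^2=X^6+1$, and let $\D$ be the curve $s^6=b(t)$. Then $x=sX$, $y=s^3Y$ identifies the surface birationally with $(\C\times\D)/\mu_6$, where $\zeta$ sends $(X,Y,s)$ to $(\zeta^{-1}X,\zeta^{-3}Y,\zeta s)$.

The curve $\C/\mu_2$ has genus one and $\C/\mu_6$ is rational. Hence $\C/\mu_2$ has $j$-invariant zero and is supersingular, and its $H^1$ is the sum of the two characters of order three. The curve $\D/\mu_2$ is $v^3=t^2(t^2+t+1)$. With $w=v/t$ and $z=t-1/t$ it becomes the genus-two curve
\[
 z^2=f(w)=w^6-2w^3-3 .
\]
The coefficients of $w^4,w^3,w^9,w^8$ in $f^2$ are $0,2,1,0$ modulo five. They form the Cartier--Manin matrix, which is invertible, so this curve is ordinary. As $\D/\mu_6$ is rational, only characters of order three occur in $H^1(\D/\mu_2)$. An eigenvalue of slope $0$ there can therefore be paired with one of slope $1/2$ in $H^1(\C/\mu_2)$ to give a $\mu_6$-invariant class.
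\end{proof}

\subsection{The generic case}
The three lemmas determine the monodromy:

\begin{theorem}\label{thm_monodromy}
For each of the families \textup{(Q)}, \textup{(S)}, and \textup{(W)}, the group $\mathbf{G}$ contains $\operatorname{SO}(V)$. The same holds for the full family (\ref{Xsurface}) in characteristic five.
\end{theorem}
\begin{proof}
Otherwise, by Lemmas~\ref{lem_Larsen} and~\ref{lem_moments}, the group $\pi_1(U)$ acts on $V$ through a finite quotient. Choose a point of $\mathbb{A}^m(\F_q[[u]])$ with generic point in $U$ whose closed point is the member found in Lemma~\ref{lem_special}. After a finite base change, the resulting family has a simultaneous resolution \cite{Ar}. By smooth and proper base change, the resolved special fiber is supersingular, a contradiction. The last statement follows because the full family contains (S).
\end{proof}

\begin{corollary}\label{cor_Picard}
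In each of the three families, the generic member and a Zariski dense set of members over $\F_p(u)$ satisfy the following:
\begin{enumerate}
\item The Zariski closure of the image of the Galois group contains $\operatorname{SO}(V)$.
\item The geometric Picard number is one in cases \textup{(Q)} and \textup{(S)}, and two in case \textup{(W)}.
\item Only scalar endomorphisms of $V$ commute with an open subgroup of the Galois group.
\end{enumerate}
\end{corollary}
\begin{proof}
For the generic member, (1) is Theorem~\ref{thm_monodromy}. To specialize, we use Serre's argument \cite[\S10.6]{Se}. The image $\Pi$ of $\pi_1(U)$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. The corresponding finite \'etale cover of $U$ stays connected over $\F_p(u)$. This field is Hilbertian, so the fiber of the cover is connected over a Zariski dense set of points of $U(\F_p(u))$. At such a point the Galois group surjects onto the Frattini quotient of $\Pi$, hence onto $\Pi$.

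Since $\operatorname{SO}(V)$ is connected, (1) holds for every open subgroup as well. This gives (3). It also gives (2), because each divisor class is fixed by an open subgroup and $\operatorname{SO}(V)$ fixes no nonzero vector.
\end{proof}

\begin{remark}\label{rem_zero}
Over $\mathbb{C}$, a family of K3 surfaces with such monodromy cannot be dominated by products $\C\times\D$ in which $\C$ is constant. After a generically finite base change, $V$ would be a summand of the local system $H^1(\D)$. But an irreducible complex local system carries at most one polarizable variation of Hodge structure up to a shift \cite[Prop.~1.13]{De2}, and $V$ has three nonzero Hodge numbers while $H^1(\D)$ has two.
\end{remark}

\section{Application to rational points}
By Proposition~\ref{prop_points}, one suitable rational point on a member of the pencil produces infinitely many. A multisection of genus at most one supplies such a point on infinitely many members.

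\begin{theorem}\label{thm_potential}
Let $\X$ be a smooth surface as in Equation~(\ref{Xsurface}) over a field $K$ that is not algebraic over $\F_p$. Then $\X(L)$ is Zariski dense for some finite extension $L$ of $K$.
\end{theorem}
\begin{proof}
We may assume that $K$ is finitely generated and contains $\F_{p^2}$. Let $\X^\circ$ be the open set $t_1b\neq0$. Lemma~\ref{lem_torsor} gives a $K$-morphism $\gamma\colon\X^\circ\to\C/\Gamma$ that is non-constant on each member of the pencil. Call a point of $\C/\Gamma$ \emph{constant} if it is defined over $\bar\F_p$. Since $\bar K\ne\bar\F_p$, there is a point $P_0\in\X^\circ(\bar K)$ such that $\gamma(P_0)$ is not constant.

There is an integral curve $R$ of geometric genus at most one through $P_0$. Indeed, $\X_{\bar K}$ and $P_0$ lift to the ring of Witt vectors of $\bar K$. In characteristic zero, every point of a projective K3 surface lies on such a curve, by the theorem of Bogomolov and Mumford \cite[Ch.~13, \S2]{Hu}. All components of the reduction of that curve again have geometric genus at most one.

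The member of the pencil through $P_0$ is smooth of genus at least two, so $R$ is not contained in it, and $t$ is non-constant on $R$. An elliptic curve over $\bar K$ has a point of infinite order \cite[Thm.~10.1]{FJ}. Hence, whether the genus is zero or one, there is a finite extension $L$ over which $R$ is defined and $R(L)$ is infinite.

The field $L\cap\bar\F_p$ is finite, so $(\C/\Gamma)(L)$ has only finitely many constant points. The restriction of $\gamma$ to $R\cap\X^\circ$ either has finite fibers or takes the single value $\gamma(P_0)$. In both cases, $\gamma(P)$ is not constant for all but finitely many $P\in R(L)$. By Proposition~\ref{prop_points}, the member of the pencil through each such $P$ has infinitely many $L$-points. The closure of $\X(L)$ thus contains infinitely many members of the pencil, and so it is $\X$.
\end{proof}

For the family (S), no extension of the ground field is needed:

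\begin{theorem}\label{thm_ground}
Let $K$ be a field of characteristic five that is not algebraic over $\F_5$. On every smooth surface
\begin{equation}\label{explicit}
 y^2=x^6+a(t_0,t_1)\,x+t_0^2t_1^2\,(t_0^2+t_0t_1+t_1^2)
\end{equation}
over $K$, the $K$-rational points are Zariski dense.
\end{theorem}
\begin{proof}
We may assume that $K$ is finitely generated. The curve $x=0$ is birational to the conic $z^2=t^2+t+1$, which has a rational point. Hence, for infinitely many $t\in K$, the member of the pencil over $t$ is smooth and has a $K$-point with $x=0$.

Smoothness of the surface implies $a\neq0$. Since $b$ has a simple root, the rational function $a^6/b^5$ is not constant. It therefore takes a value in the finite field $K\cap\bar\F_5$ for only finitely many $t$. By Proposition~\ref{prop_points}, infinitely many members of the pencil have infinitely many $K$-points.
\end{proof}

\begin{corollary}\label{cor_main}
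For $p=3$ and $p=5$, there is a K3 surface $\X$ over $\F_p(u)$ with all of the following properties:
\begin{enumerate}
\item $\X$ has geometric Picard number one, and the Zariski closure of the Galois action on its primitive cohomology contains $\operatorname{SO}(21)$.
\item $\X$ is geometrically birational to a quotient of a product of two curves by a finite group.
\item $\X$ has a dominant rational self-map of degree $p^2$ over $\F_p(u)$.
\item The rational points of $\X$ are Zariski dense over a finite extension of $\F_p(u)$, and over $\F_5(u)$ itself if $p=5$.
\end{enumerate}
Such surfaces are Zariski dense in the families \textup{(Q)} and \textup{(S)}.
\end{corollary}
\begin{proof}
Take the surfaces of Corollary~\ref{cor_Picard}, and apply Proposition~\ref{prop_K3} and Theorems~\ref{thm_potential} and~\ref{thm_ground}.
\end{proof}

\end{document}
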